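\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathsf E}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\eps}{\varepsilon}
\def\1{\mathbf 1}

\begin{document}
\title[Noncommutative variational inequalities]{Noncommutative variational inequalities for averaging operators and martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hong and Xu estimated the square function of the differences between lacunary ball averages and dyadic conditional expectations on noncommutative $L_p$-spaces. We replace this square function by the strong $2$-variation over all radii. One decomposition and one pair of operator majorants serve all partitions at once, even at the weak type $(1,1)$ endpoint. We also prove weak type $(1,1)$ and strong type $(p,p)$ inequalities for the $q$-variation, $q>2$, of the averages themselves and of arbitrary noncommutative martingales. The symmetric form of the strong type inequality holds if and only if $q>p'$. An asymmetric form holds for all $1<p<\infty$ and $q>2$, and we determine its exact range.
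\end{abstract}
\maketitle

\section{Introduction}
Variational inequalities go back to L\'epingle \cite{Lep} for martingales and to Bourgain \cite{Bou} for ergodic averages; see \cite{JKRW,JRW} for the full range of exponents and for higher dimensions. They strengthen the maximal inequalities, whose noncommutative forms are due to Cuculescu \cite{Cuc} and Junge \cite{J} for martingales, and to Mei \cite{Mei} for averages on Euclidean space. The classical passage from martingales to averages uses a square function that compares the two. Hong and Xu \cite{HX}, building on Parcet's Calder\'on-Zygmund theory \cite{Par}, proved the weak type $(1,1)$, $(L_\infty,\BMO)$ and strong type $(p,p)$ estimates of that square function for operator-valued functions.

Their theorem has been extended to differential transforms \cite{Xu,LWXZ}, to an arbitrary fixed sequence of radii by Hong, Liu and Xu \cite{HLX}, and to groups by Hong, Liu, Ray and Xu \cite{HLRX} and Bikram and Saha \cite{BS}. Oscillation estimates along a fixed sequence appear in \cite{HW}. In these results the sequence is chosen before the norm is taken. A variational inequality has the supremum over sequences \emph{inside} the norm. Its classical proof selects a sequence at each point by stopping times, which is not possible for operators. To our knowledge, no noncommutative inequality of this kind has been proved. The purpose of this paper is to supply such inequalities.

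Let $(\M,\tau)$ be a von Neumann algebra with a normal semifinite faithful trace, and let $\N=L_\infty(\R^d)\overline\otimes\M$ carry the trace $\varphi=\int\otimes\tau$. For $t\in\R$, let $B_t$ be the ball with center $0$ and radius $2^{-t}$. Let $\E_k$ be the conditional expectation given by the dyadic cubes of side $2^{-k}$. Put
$$K_t=|B_t|^{-1}\1_{B_t},\qquad M_tf=K_t*f,\qquad T_t=M_t-\E_{\lfloor t\rfloor}.$$

A \emph{path} is a family $X=(X_t)$ of measurable operators. A \emph{partition} is a finite sequence $t_0<\dots<t_N$, and we write $\Delta_iX=X_{t_i}-X_{t_{i-1}}$. A positive measurable operator $a$ is a \emph{column majorant} of $(X_t)_{t\in\R}$ if
\begin{equation}\label{maj}
\sum_{k\in F}|X_k|^2+\sum_i|\Delta_iX|^2\le a^2
\end{equation}
for every finite set $F\subset\Z$ and every partition. For $E=L_p$ or $E=L_{1,\infty}$, let $\|X\|_{E(\N;V_2^c)}$ be the infimum of $\|a\|_E$ over all column majorants, and let $\|X\|_{E(\N;V_2^r)}=\|X^*\|_{E(\N;V_2^c)}$. If $E=L_p$ with $p\ge2$, the norm of $E(\N;V_2^{rc})$ is the maximum of these two. In the other cases it is
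$$\|X\|_{E(\N;V_2^{rc})}=\inf_{X=X'+X''}\big(\|X'\|_{E(\N;V_2^c)}+\|X''\|_{E(\N;V_2^r)}\big).$$
The space $\BMO_d$ below is the dyadic $\BMO$ space of $\N\overline\otimes\mathcal B(\ell_2)$, recalled in Section 2.

\begin{thm}\label{A}
The following assertions hold, with constants independent of $\M$.
\begin{itemize}
\item[(i)] For $f\in L_1(\N)$,
$$\|(T_tf)_{t\in\R}\|_{L_{1,\infty}(\N;V_2^{rc})}\le C_d\|f\|_1.$$
\item[(ii)] There is a sequence $(U_n)$ of linear operators, containing all the $T_k$ with $k\in\Z$, such that $C(\sum_n|U_nf|^2)^{1/2}$ is a column majorant of $(T_tf)_{t\in\R}$ for every $f\in L_2(\N)$, and such that, uniformly over finite sums,
$$\Big\|\sum_nU_nf\otimes e_{n1}\Big\|_{\BMO_d}+\Big\|\sum_nU_nf\otimes e_{1n}\Big\|_{\BMO_d}\le C_d\|f\|_\infty,\qquad f\in\N.$$
\item[(iii)] For $1<p<\infty$ and $f\in L_p(\N)$,
$$\|(T_tf)_{t\in\R}\|_{L_p(\N;V_2^{rc})}\le C_{p,d}\|f\|_p.$$
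\end{itemize}
\end{thm}

Keeping only the first sum in \eqref{maj} gives the main theorem of \cite{HX}. Fixing one partition and adding the martingale square function gives, on $\R^d$, the weak and strong type estimates of \cite{HLRX}. For scalar functions, the least majorant is the pointwise supremum over all partitions.

We next consider the averages $M_t$ themselves, and martingales. Here the exponent of variation must exceed $2$, already for scalar functions; see \cite{JW}. For a bounded path $y$ and $1\le q<\infty$, set
$$|y|_q=\sup\Big(\sum_i\|\alpha(\Delta_iy)\beta\|_q^q\Big)^{1/q},\qquad \|y\|_{V_q}=\sup_t\|y_t\|_\infty+|y|_q,$$
where the first supremum runs over all partitions and all $\alpha,\beta$ in the unit ball of $L_{2q}(\N)$. For $0<\theta<1$, define
$$\|X\|_{L_p^\theta(\N;V_q)}=\inf\big\{\|a\|_{p/\theta}\|y\|_{V_q}\|b\|_{p/(1-\theta)}:\ X_t=ay_tb\text{ for all }t\big\}.$$
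The symmetric case $\theta=1/2$ follows Pisier's construction of vector-valued spaces \cite{Pi}, and we denote it by $L_p(\N;V_q)$. Asymmetric factorizations of maximal functions were studied in \cite{J,HJP}. If $\N$ is commutative, every $\theta$ gives the usual $L_p$-norm of the pointwise $q$-variation norm. Primes on exponents denote conjugate exponents.

\begin{thm}\label{B}
Let $\Phi=(\Phi_t)$ be either the family $(M_t)_{t\in\R}$, or the sequence $(\mathcal E_n)_{n\ge1}$ of trace preserving conditional expectations of a filtration in an arbitrary semifinite algebra $(\N,\varphi)$. Let $2<q<\infty$. The constants below depend only on $d$ and on the indicated exponents.
\begin{itemize}
\item[(i)] For $f\in L_1(\N)$ and $\lambda>0$, there is a projection $e$ with
$$\|(e\,\Phi_tf\,e)_t\|_{V_q}\le C_q\lambda\qquad\text{and}\qquad\lambda\varphi(1-e)\le C\|f\|_1.$$
\item[(ii)] Let $1<p<\infty$, $0<\theta\le1/2$ and $\theta<p/(2q')$. For $f\in L_p(\N)$, we can write $\Phi f=X+X'$ with
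$$\|X\|_{L_p^\theta(\N;V_q)}+\|X'\|_{L_p^{1-\theta}(\N;V_q)}\le C_{p,q,\theta}\|f\|_p.$$
If $q>p'$, then $\|\Phi f\|_{L_p(\N;V_q)}\le C_{p,q}\|f\|_p$.
\item[(iii)] Both for averages and for martingales, the first estimate in {\rm(ii)} is false when $p/(2q')\le\theta\le1/2$, and the second is false when $q\le p'$.
\end{itemize}
\end{thm}

\begin{remark}
The value $\theta=1/4$ is admissible for all $p>1$ and $q>2$, and no larger value is. Thus Theorem \ref{B} contains the classical variational inequalities in their whole range. The restriction $q>p'$ in the symmetric estimate has no commutative counterpart.
\end{remark}

Let us describe the proofs. We expand the parameter $t$ in binary digits, as in the Rademacher-Menshov theorem and its variational form \cite{LL}. The resulting square functions decay geometrically for $p>1$, but not for $p=1$. At the endpoint we stop the expansion of each block $p_nfp_m$, where the $p_n$ are the Cuculescu differences, when it reaches the finer of the two scales $n$ and $m$. The remainder has a small column majorant or a small row majorant. We then combine all heights by triangular truncation, an idea that Randrianantoanina \cite{Ran} used for martingale square functions.

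For Theorem \ref{B} we adopt the viewpoint of Pisier and Xu \cite{PX} and of Mirek, Stein and Zorin-Kranich \cite{MSZ}: a path has few jumps if it is uniformly close to a path of small total variation. In place of stopping times we apply the Skorokhod reflection map through the functional calculus; see \cite{Lo} for its use with scalar processes. The passage to strong type adapts the block argument of Cadilhac and Ricard \cite{CR} for the Marcinkiewicz theorem of Junge and Xu \cite{JX}.

Section 2 contains the preliminaries. The three parts of Theorem \ref{A} are proved in Sections 3, 4 and 5. Section 6 proves Theorem \ref{B} (i) and (ii), and the counterexample is in the Appendix.

\section{Preliminaries}
\subsection{Noncommutative $L_p$-spaces and martingales}
We refer to \cite{PX2} for noncommutative $L_p$-spaces and their interpolation. For $a\ge0$ we write $\varphi(a>\lambda)=\varphi(\1_{(\lambda,\infty)}(a))$, so that $\|a\|_{1,\infty}=\sup_\lambda\lambda\varphi(a>\lambda)$. For every projection $e$,
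\begin{equation}\label{cheb}
\varphi(a>\lambda)\le\varphi(1-e)+\lambda^{-2}\varphi(ea^2e).
\end{equation}
Indeed, if $P=\1_{(\lambda,\infty)}(a)$, then $P-P\wedge e$ is subequivalent to $1-e$, while $\lambda^2\varphi(P\wedge e)\le\varphi(ea^2e)$.

The spaces $E(\N;\ell_2^{rc})$ are built from $\|(\sum|x_n|^2)^{1/2}\|_E$ and its row version by the same rule as $E(\N;V_2^{rc})$. The noncommutative Khintchine inequalities \cite{LP,C} say that, for $E=L_p$ with $1\le p<\infty$ and for $E=L_{1,\infty}$, this norm is equivalent to $\|\sum\rho_n\otimes x_n\|_E$. Here $(\rho_n)$ is a Rademacher sequence.

For a martingale $h$ with differences $dh_n$, the norm $\|h\|_{\BMO}$ is the larger of $\sup_n\|\mathcal E_n\sum_{m\ge n}|dh_m|^2\|_\infty^{1/2}$ and the same quantity for $h^*$. For the dyadic filtration it is equivalent to $\|h\|_{\BMO_d}$, the larger of
$$\sup_{Q\text{ dyadic}}\Big\|\frac1{|Q|}\int_Q|h-h_Q|^2\Big\|^{1/2},\qquad h_Q=\frac1{|Q|}\int_Qh,$$
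and the same quantity for $h^*$. Replacing $h_Q$ by another constant can only increase this expression. As in \cite{HX}, we use Musat's theorem \cite{Mu}:
\begin{equation}\label{musat}
[\BMO,L_2]_{2/p}=L_p,\qquad 2<p<\infty,
\end{equation}
with constants depending only on $p$.

\subsection{Majorants}
Let $\Gamma_l=2^{-l}\Z$ for $l\ge0$. The intervals $[u,u+2^{-l})$, $u\in\Gamma_l$, are the \emph{cells of order $l$}. A \emph{step path of order $l$} is a path that is constant on each of them.

\begin{lem}\label{glue}
{\rm(a)} Suppose that for each cell $J$ of order $l$ we have $|X_t|^2\le b_J$ for $t\in J$, and $\sum_i|\Delta_iX|^2\le b_J$ for all partitions in $J$. If $\sum_Jb_J$ converges in measure, then $(6\sum_Jb_J)^{1/2}$ is a column majorant of $X$. For a step path this gives the majorant $(6\sum_{t\in\Gamma_l}|X_t|^2)^{1/2}$.

{\rm(b)} For $E=L_p$, $1\le p<\infty$, and for $E=L_{1,\infty}$,
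$$\Big\|\sum_nX^n\Big\|_{E(\N;V_2^c)}\le3\Big(\sum_n\|X^n\|_{E(\N;V_2^c)}^{2/3}\Big)^{3/2}.$$
If the right side is finite, the series converges unconditionally in measure for each $t$.
\end{lem}
\begin{proof}
(a) The values at the integers and the increments inside cells each contribute at most $\sum b_J$. An increment from $J$ to another cell $J'$ contributes at most $2b_J+2b_{J'}$, and each cell takes part in at most two such increments.

(b) For positive $h_n$ we have $\|(\sum h_n^2)^{1/2}\|_E\le3\sum\|h_n\|_E$. In $L_p$ this follows from the triangle inequality for columns. In $L_{1,\infty}$, use \eqref{cheb} with $e=\bigwedge\1_{[0,\lambda]}(h_n)$, together with $\varphi(h_n^2\1_{[0,\lambda]}(h_n))\le2\lambda\|h_n\|_{1,\infty}$. If $a_n$ majorizes $X^n$ and the positive weights $w_n$ have sum $1$, operator convexity shows that $(\sum w_n^{-1}a_n^2)^{1/2}$ majorizes every partial sum. Take $w_n$ proportional to $\|a_n\|_E^{2/3}$. Since \eqref{maj} implies $|X_t|^2\le2a^2$, the same estimate for the tails gives convergence. Finally, \eqref{maj} passes to limits in measure.
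\end{proof}

\subsection{General notation}
We write $A\lesssim B$ if $A\le CB$, with $C$ depending only on $d$ and on fixed exponents. The set of dyadic cubes of side $2^{-n}$ is $\Q_n$, and $f_n$ denotes the $n$-th conditional expectation of $f$.

Let $\N_{c,+}$ be the set of positive elements of $\N\cap L_1(\N)$ with compact support in $\R^d$. For a general filtration we drop the support condition. Splitting into four positive parts and truncating, we can write any $f\in L_p(\N)$, $1\le p<\infty$, as
\begin{equation}\label{dense}
f=\sum_{n\ge0}c_nf^{(n)},\qquad |c_n|=1,\quad f^{(n)}\in\N_{c,+},\quad\|f^{(n)}\|_p\lesssim2^{-n}\|f\|_p.
\end{equation}

Put $[t]_l=2^{-l}\lfloor2^lt\rfloor$ and
$$D_t^0=T_{\lfloor t\rfloor},\qquad D_t^l=M_{[t]_l}-M_{[t]_{l-1}}\ \ (l\ge1),\qquad R_t^l=M_t-M_{[t]_l}\ \ (l\ge0).$$
Then $D^lf$ is a step path of order $l$, and $R_t^l$ has norm $\lesssim2^{-l}$ on every $L_p(\N)$. In particular $T_t=\sum_{l\ge0}D_t^l$. We set
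$$S_lf=\Big(\sum_{t\in\Gamma_l}|D_t^lf|^2\Big)^{1/2},\qquad\eta_l=\big((l+1)2^{-l}\big)^{1/2}.$$

\section{Weak type $(1,1)$ estimates}
By \eqref{dense} and Lemma \ref{glue} (b), it is enough to prove Theorem \ref{A} (i) for $f\in\N_{c,+}$. We fix such an $f$. Note that $\|f_n\|_\infty\to0$ as $n\to-\infty$.

\subsection{Calder\'on-Zygmund decomposition}
Fix $\lambda>0$. Cuculescu's projections \cite{Cuc} are defined by $q_n=1$ for $n$ near $-\infty$ and $q_n=q_{n-1}\1_{[0,\lambda]}(q_{n-1}f_nq_{n-1})$. Put $p_n=q_{n-1}-q_n$, $q_\infty=\bigwedge q_n$ and $m_n=\varphi(p_nf)$. Then
\begin{equation}\label{cuc}
q_nf_nq_n\le\lambda,\qquad p_nf_nq_n=0,\qquad\lambda\varphi(p_n)\le m_n,\qquad\sum_nm_n\le\|f\|_1.
\end{equation}
These properties hold for any filtration. In the dyadic case, $f_n\le2^df_{n-1}$ also gives $q_{n-1}f_nq_{n-1}\le2^d\lambda$. Following Cadilhac, Conde-Alonso and Parcet \cite{CCP}, set
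$$g=q_\infty fq_\infty+\sum_np_nf_np_n,\qquad b_n=q_{n-1}fp_n+p_nfq_n-p_nf_np_n.$$
We have $0\le g\le2^d\lambda$, $\|g\|_1=\|f\|_1$ and $\E_nb_n=0$. Since $b_n+p_nf_np_n=q_{n-1}fq_{n-1}-q_nfq_n$, telescoping in $L_1(\N)$ gives
\begin{equation}\label{tel}
q_Nfq_N=g-\sum_{n\le N}p_nf_np_n+\sum_{n>N}b_n.
\end{equation}

Let $p_Q$ be the value of $p_n$ on $Q\in\Q_n$. For an integer $s\ge0$, define
$$\zeta_s=1-\bigvee_Qp_Q\1_{(2^{s+1}+1)Q},\qquad\zeta=\zeta_0.$$
These projections decrease with $s$, they lie below $q_\infty$, and
\begin{equation}\label{zeta}
\lambda\varphi(1-\zeta_s)\lesssim2^{sd}\|f\|_1,\qquad\zeta_s(x)p_n(y)=0\ \text{ if }|x-y|<2^{s-n}.
\end{equation}

\subsection{Technical lemmas}
For an interval $I\subset[k,k+1]$ with endpoints $u\le v$, put
$$\kappa_I=C_d2^{kd}\big(\1_{B_u\setminus B_v}+(v-u)\1_{B_k}\big),$$
with $C_d$ so large that $|K_u-K_v|\le\kappa_I$. The function $\kappa_I$ is additive in $I$. The first lemma is a form of the boundary estimate used in \cite{HX}.

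\begin{lem}\label{shell}
Let $s\ge0$. Let $\kappa$ be either $\kappa_I$, with $I\subset[k,k+1]$ and $|I|\le2^{-s}$, or $2^{kd}$ times the indicator of the closed $\sqrt d\,2^{-k-s}$-neighborhood of $\partial B_u$, with $u\in[k,k+1]$. Then for $h\ge0$,
$$\|\kappa*h\|_1\lesssim2^{-s}\|h\|_1,\qquad\|\kappa*h\|_\infty\lesssim2^{-s}\|\E_{k+s}h\|_\infty.$$
\end{lem}
\begin{proof}
The cubes of $\Q_{k+s}$ that meet a translate of the shell in question have total measure $\lesssim2^{-s-kd}$. Those that meet a translate of $B_k$ have total measure $\lesssim2^{-kd}$. This bounds $\int\kappa$. For the second estimate, enlarge the integrals to these unions of cubes, on which $h$ and $\E_{k+s}h$ have the same integral.
\end{proof}

We combine this with the operator Cauchy-Schwarz inequality. If $|H|\le\kappa$ are scalar functions, $h\ge0$, and $P,P'$ are projection-valued functions, then
\begin{equation}\label{CS}
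\Big|\int H\,PhP'\Big|^2\le\Big\|\int\kappa\,PhP\Big\|\int\kappa\,P'hP'.
\end{equation}

\begin{lem}\label{L2}
For $h\in L_2(\N)$ and $l\ge0$, we have $\|S_lh\|_2\lesssim\eta_l\|h\|_2$.
\end{lem}
\begin{proof}
For $l=0$ this is the case $p=2$ of \cite[Theorem 1.1]{HX}. Let $l\ge1$. We have $\widehat K_t(\xi)=\psi(2^{-t}|\xi|)$, where $|\psi(r)|+|\psi'(r)|\lesssim\min(1,r^{-1})$. For $t\in[k,k+1)$, the multiplier of $D_t^l$ is therefore $\lesssim\min(2^{-l}r,2^{-l},r^{-1})$, with $r=2^{-k}|\xi|$. The squares of these bounds have sum $\lesssim(l+1)4^{-l}$ over $k$. Each $k$ accounts for $2^l$ points of $\Gamma_l$, so Plancherel's theorem gives the result.
\end{proof}

\subsection{The expansion at one height}
For integers $s,\sigma\ge1$, define a path by
$$Y_t^{s,\sigma}=R_t^{s\vee\sigma}(p_{k+s}fp_{k+\sigma}),\qquad k=\lfloor t\rfloor.$$
Its adjoint is $Y^{\sigma,s}$.

\begin{prop}\label{key}
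We have $\zeta(M_tf)\zeta\lesssim\lambda$ and $\|\zeta(T_tf)\zeta\|_\infty\lesssim\lambda$ for all $t$. There are selfadjoint step paths $Z^l$ of order $l$ such that
\begin{gather}
\zeta(T_tf)\zeta=\sum_{l\ge0}\zeta\Big(Z_t^l+\sum_{s\vee\sigma=l}Y_t^{s,\sigma}\Big)\zeta\quad\text{in }L_1(\N),\label{exp}\\
\sum_{t\in\Gamma_l}\|Z_t^l\|_2^2\lesssim\eta_l^2\lambda\|f\|_1.\label{Z}
\end{gather}
Moreover, $\zeta_sY^{s,\sigma}=0$, and
\begin{equation}\label{Y}
\|Y^{s,\sigma}\|_{L_2(\N;V_2^c)}^2\lesssim2^{-s}\lambda\|f\|_1,\qquad\sup_t\|Y_t^{s,\sigma}\|_\infty\lesssim2^{-(s+\sigma)/2}\lambda.
\end{equation}
\end{prop}
\begin{proof}
Throughout, $k=\lfloor t\rfloor$. By \eqref{zeta}, $\zeta(x)q_k(y)=\zeta(x)$ when $|x-y|<2^{-k}$. So we may replace $f$ by $F=q_kfq_k$ in $\zeta(M_tf)\zeta$ and in $\zeta(T_tf)\zeta$. Since $\E_kF\le\lambda$, Lemma \ref{shell} with $s=0$ gives the first assertion.

\emph{The expansion.} Let $G_l=(q_k-q_{k+l})f(q_k-q_{k+l})$ for $l\ge0$. Then $G_0=0$ and $G_l-G_{l-1}=\sum_{s\vee\sigma=l}p_{k+s}fp_{k+\sigma}$. From $R_t^{l-1}=D_t^l+R_t^l$ we obtain
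$$R_t^{l-1}(F-G_{l-1})-R_t^l(F-G_l)=D_t^l(F-G_{l-1})+\sum_{s\vee\sigma=l}Y_t^{s,\sigma}.$$
Also $\|R_t^l(F-G_l)\|_1\to0$. Summing, with $G_{-1}=0$, we get
$$T_tF=\sum_{l\ge0}\Big(D_t^l(F-G_{l-1})+\sum_{s\vee\sigma=l}Y_t^{s,\sigma}\Big).$$
Put $N=k+\max(l-1,0)$ and $\pi=q_k-q_N$. Then
$$F-G_{l-1}=q_Nfq_N+q_Nf\pi+\pi fq_N.$$
Insert \eqref{tel}, and note that $\zeta D_t^l(p_nf_np_n)=0$ for $n\le k$. This proves \eqref{exp} with
$$Z_t^l=D_t^lg+D_t^l\Big(q_Nf\pi+\pi fq_N-\sum_{k<n\le N}p_nf_np_n\Big)+\sum_{s\ge\max(l,1)}D_t^lb_{k+s}.$$

\emph{The step paths.} The first term satisfies \eqref{Z} by Lemma \ref{L2}. The second vanishes for $l\le1$. For $l\ge2$, the kernel of $D_t^l$ is dominated by some $\kappa_I$ with $|I|\le2^{-l}$. As $\E_N(q_Nfq_N)\le\lambda$, inequality \eqref{CS} and Lemma \ref{shell} give
$$\|D_t^l(q_Nf\pi)\|_2^2\le\|\kappa_I*(q_Nfq_N)\|_\infty\|\kappa_I*(\pi f\pi)\|_1\lesssim4^{-l}\lambda\sum_{k<n\le N}m_n.$$
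The same bound holds for the adjoint, and for the positive function $\sum_{k<n\le N}p_nf_np_n$, which is at most $2^d\lambda$. The sum over $t\in\Gamma_l$ is $\lesssim l2^{-l}\lambda\|f\|_1$.

For the third term, let $n=k+s$ and $u\in[k,k+1)$. Since $\E_nb_n=0$, we have $\E_kb_n=0$, and only the cubes of $\Q_n$ that meet $x+\partial B_u$ contribute to $M_ub_n(x)$. Restrict the integral to these cubes. Apply \eqref{CS} and the second case of Lemma \ref{shell} to each of $q_{n-1}fp_n$, $q_nfp_n=(p_nfq_n)^*$ and $p_nf_np_n$. This gives $\|M_ub_n\|_2^2\lesssim4^{-s}\lambda m_n$, whence
$$\Big(\sum_{t\in\Gamma_l}\|D_t^lb_{\lfloor t\rfloor+s}\|_2^2\Big)^{1/2}\lesssim2^{l/2-s}(\lambda\|f\|_1)^{1/2}.$$
Summing over $s\ge\max(l,1)$ completes the proof of \eqref{Z}.

\emph{The remainders.} The kernel of $R_t^l$ is supported in $B_k$, so \eqref{zeta} gives $\zeta_sY^{s,\sigma}=0$. Let $J\subset[k,k+1)$ be a cell of order $s\vee\sigma$. The path $Y^{s,\sigma}$ vanishes at the left endpoint of $J$. For $I=[u,v]\subset J$, inequality \eqref{CS} and Lemma \ref{shell} give
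$$|Y_v^{s,\sigma}-Y_u^{s,\sigma}|^2\lesssim2^{-s}\lambda\,\kappa_I*(p_{k+\sigma}fp_{k+\sigma}).$$
The right side is additive in $I$. Hence Lemma \ref{glue} (a) applies with $b_J=C2^{-s}\lambda\,\kappa_J*(p_{k+\sigma}fp_{k+\sigma})$. By Lemma \ref{shell} again,
$$\sum_J\varphi(b_J)\lesssim2^{-s}\lambda\sum_km_{k+\sigma},\qquad\|b_J\|_\infty\lesssim2^{-s-\sigma}\lambda^2.$$
This proves \eqref{Y}.
\end{proof}

\subsection{Conclusion}
We now construct one decomposition that does not depend on the height.

\begin{proof}[Proof of Theorem \ref{A} (i)]
Assume $\|f\|_1=1$. An additional superscript $j\in\Z$ marks the objects constructed at height $\lambda=2^j$. Define
$$e_i=\bigwedge_{j\ge i}\zeta^{\,j}_{\lfloor(j-i)/(2d)\rfloor},\qquad\delta_i=e_i-e_{i-1},\qquad\delta_{-\infty}=\bigwedge_ie_i.$$
The $e_i$ increase, and \eqref{zeta} gives $\varphi(1-e_i)\lesssim\sum_{j\ge i}2^{(j-i)/2}2^{-j}\lesssim2^{-i}$. So the $\delta_i$, $i\in\Z\cup\{-\infty\}$, have sum $1$. By construction,
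\begin{equation}\label{kill}
e_j\le\zeta^{\,j},\qquad e_{j-2ds}Y^{s,\sigma,j}=0.
\end{equation}
Taking $2^i$ comparable to $\lambda/\eta$ in \eqref{cheb}, we see that
\begin{equation}\label{crit}
\varphi(e_ia^2e_i)\lesssim\eta^22^i\ \text{ for all }i\quad\Longrightarrow\quad\|a\|_{1,\infty}\lesssim\eta.
\end{equation}

Let $\widehat e_j=e_{j-1}+\frac12\delta_j$, and set
$$\widetilde Z^l=\sum_{j\in\Z}\widehat e_jZ^{l,j}\delta_j,\qquad\widetilde Y^{s,\sigma,m}=\sum_{j\in\Z}\delta_{j-m}Y^{s,\sigma,j}\delta_j\quad(0\le m<2ds).$$
For each $t$ these series converge in measure: the part with $j\le0$ converges in $L_2$, and the tails at $+\infty$ have right supports of small trace.

The path $\widetilde Z^l$ is a step path of order $l$, and $\sum_{t\in\Gamma_l}\|\widetilde Z_t^le_i\|_2^2\lesssim\eta_l^22^i$ by \eqref{Z}. Hence $\sum_{t\in\Gamma_l}|\widetilde Z_t^l|^2$ converges in measure, by \eqref{cheb}. Lemma \ref{glue} (a) and \eqref{crit} give
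$$\|\widetilde Z^l\|_{L_{1,\infty}(\N;V_2^c)}\lesssim\eta_l.$$

Let $a_j$ and $a_j'$ be the column majorants of $Y^{s,\sigma,j}$ and of its adjoint provided by \eqref{Y}. The summands of $\widetilde Y^{s,\sigma,m}$ have orthogonal left supports and orthogonal right supports. Therefore this path and its adjoint have the column majorants
$$\Big(\sum_j\delta_ja_j^2\delta_j\Big)^{1/2}\qquad\text{and}\qquad\Big(\sum_j\delta_{j-m}(a_j')^2\delta_{j-m}\Big)^{1/2}.$$
Since $\|a_j\|_2^2\lesssim2^{j-s}$ and $\|a_j'\|_2^2\lesssim2^{j-\sigma}$, \eqref{crit} yields
$$\|\widetilde Y^{s,\sigma,m}\|_{L_{1,\infty}(\N;V_2^c)}\lesssim2^{-s/2},\qquad\|\widetilde Y^{s,\sigma,m}\|_{L_{1,\infty}(\N;V_2^r)}\lesssim2^{(m-\sigma)/2}.$$
We use the first bound when $\sigma\le4ds$; there are $O(s^2)$ such terms for each $s$. We use the second when $\sigma>4ds$. It is then $\lesssim2^{-\sigma/4}$, and there are $O(\sigma^2)$ such terms for each $\sigma$. Put $c_0=1/2$ and $c_m=1$ for $m\ge1$. By Lemma \ref{glue} (b), the path
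$$X=\sum_l\widetilde Z^l+\sum_{s,\sigma}\ \sum_{0\le m<2ds}c_m\widetilde Y^{s,\sigma,m}$$
has norm $\lesssim1$ in $L_{1,\infty}(\N;V_2^{rc})$.

By \eqref{exp} and \eqref{kill}, $X_t\delta_j=\widehat e_j(T_tf)\delta_j$ for $j\in\Z$, while $X_t\delta_{-\infty}=0$. Moreover $\delta_{-\infty}(T_tf)\delta_{-\infty}=0$, because $\|e_j(T_tf)e_j\|_\infty\lesssim2^j$. Thus every block $\delta_i(T_tf-X_t-X_t^*)\delta_j$ vanishes. Hence $T_tf=X_t+X_t^*$, which proves the estimate.
\end{proof}

\section{$(L_\infty,\BMO)$ estimate}
\begin{prop}\label{bmo}
For $f\in\N$, any finite row or column formed from the family $(D_t^lf)_{t\in\Gamma_l}$ has $\BMO_d$ norm $\lesssim\eta_l\|f\|_\infty$.
\end{prop}
\begin{proof}
The case $l=0$ is \cite[Theorem 1.1 (ii)]{HX}. For $l\ge1$ we use the same splitting and track the decay in $l$. By taking adjoints, it suffices to treat columns. Let $\|f\|_\infty=1$, $Q\in\Q_n$, $f'=f\1_{3Q}$ and $f''=f-f'$.

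For $\xi,\xi_t\in L_2(\M)$, Lemma \ref{L2} and its dual form give
$$\sum_t\|D_t^l(f'\xi)\|_2^2\lesssim\eta_l^2|Q|\|\xi\|_2^2,\qquad\Big\|\sum_tD_t^l(f'^*\xi_t)\Big\|_2^2\lesssim\eta_l^2|Q|\sum_t\|\xi_t\|_2^2.$$
If $h$ is the column $(D_t^lf')_t$, these say that $|Q|^{-1}\int_Qh^*h$ and $|Q|^{-1}\int_Qhh^*$ have norm $\lesssim\eta_l^2$.

Next let $k=\lfloor t\rfloor$. If $k\ge n$, then $D_t^lf''$ vanishes on $Q$. If $k<n$ and $x,x'\in Q$, then
$$\|D_t^lf''(x)-D_t^lf''(x')\|\lesssim\min(2^{-l},2^{k-n}).$$
The first bound comes from the $L_1$-norm of the kernel. The second comes from the measure of the symmetric difference of two translated balls. The squares have sum $\lesssim2^l(l+1)4^{-l}=\eta_l^2$ over $t\in\Gamma_l$. So on $Q$ the column $(D_t^lf'')_t$ stays within $C\eta_l$ of a constant in operator norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} (ii)]
Let $(U_n)$ enumerate the operators $(l+1)D_t^l$, with $l\ge0$ and $t\in\Gamma_l$. The $\BMO_d$ estimate follows from $\sum(l+1)\eta_l<\infty$. For $f\in L_2(\N)$, the series $\sum_n|U_nf|^2=\sum_l(l+1)^2(S_lf)^2$ converges in $L_1$ by Lemma \ref{L2}. The majorant property follows from $T_t=\sum_lD_t^l$, Lemma \ref{glue} (a), and operator convexity with weights proportional to $(l+1)^{-2}$.
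\end{proof}

\section{Strong type $(p,p)$ estimates}
\begin{proof}[Proof of Theorem \ref{A} (iii)]
Lemma \ref{L2}, Proposition \ref{bmo} and \eqref{musat} give
\begin{equation}\label{Sp}
\|S_lf\|_p\lesssim\eta_l\|f\|_p,\qquad2\le p<\infty.
\end{equation}
Applying this to $f$ and $f^*$ and using Lemma \ref{glue} settles the case $p\ge2$.

Let $1<p<2$. The operators $D_k^0f$ are the values of $(T_tf)$ at the integers. For $l\ge1$, the nonzero $D_t^lf$ with $t\in\Gamma_l$ are its increments over non-overlapping intervals. By part (i) and the Khintchine inequality, every finite sum $f\mapsto\sum_{t\in\Gamma_l}\rho_t\otimes D_t^lf$ is therefore of weak type $(1,1)$, uniformly in $l$. Its $L_2$ norm is $\lesssim\eta_l$. Real interpolation and the Khintchine inequality give
$$\|(D_t^lf)_{t\in\Gamma_l}\|_{L_p(\N;\ell_2^{rc})}\lesssim\eta_l^{2/p'}\|f\|_p,$$
first for finite subfamilies and then, by weak compactness, for the whole family. Extend its column and row parts to step paths of order $l$, and sum over $l$ by Lemma \ref{glue}.
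\end{proof}

\section{Variational inequalities for martingales and averages}
In this section $\Phi$ is as in Theorem \ref{B}.

\subsection{Jump estimates}
A selfadjoint path $v$ is \emph{controlled} by $A\in L_1(\N)_+$ if, for every partition, there are $A_i\ge0$ with
$$-A_i\le\Delta_iv\le A_i,\qquad\sum_iA_i\le A.$$
In that case $\Delta_iv=A_i^{1/2}u_iA_i^{1/2}$ with contractions $u_i$. The H\"older and Cauchy-Schwarz inequalities then give, for projections $\delta$ and $\delta'$,
\begin{equation}\label{ctl}
|\delta v\delta'|_1\le\|\delta A\delta\|_\infty^{1/2}\|\delta'A\delta'\|_\infty^{1/2}.
\end{equation}
A selfadjoint path $X$ is \emph{$(\eps,A)$-controlled} if $\sup_t\|X_t-v_t\|_\infty\le\eps$ for some $v$ controlled by $A$. Both parameters add under convergent sums of paths. A scalar path with this property has at most $A/\eps$ jumps of size $3\eps$.

\begin{prop}\label{jump}
Let $f\in\N_{c,+}$.

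{\rm(a)} For each $\lambda>0$ there is a projection $\zeta$ such that $\lambda\varphi(1-\zeta)\lesssim\|f\|_1$ and $\zeta(\Phi_tf)\zeta\lesssim\lambda$ for all $t$. For every $0<\eps\le\lambda$, the path $\zeta(\Phi f)\zeta$ is $(\eps,A)$-controlled for some $A$ with $\eps\|A\|_1\lesssim\lambda\|f\|_1$.

{\rm(b)} If $f\le1$ and $0<\eps\le1$, then $\Phi f$ is $(\eps,A)$-controlled for some $A$ with $\|\eps A\|_r^r\le C_r\|f\|_1$ for all $1\le r<\infty$.
\end{prop}
\begin{proof}
\emph{Martingales.} Let $(z_n)_{n\ge1}$ be a selfadjoint adapted sequence in $L_2(\N)$, and let $\chi(u)=\max(-\eps,\min(u,\eps))$. With $z_0=w_0=v_0=0$ and $dz_n=z_n-z_{n-1}$, define
$$u_n=w_{n-1}+dz_n,\qquad w_n=\chi(u_n),\qquad v_n=z_n-w_n.$$
These sequences are adapted, and $z$ is $(\eps,A)$-controlled with $A=\sum_n|dv_n|$, provided this sum is integrable. We have $dv_n=u_n-\chi(u_n)$. The scalar inequality $2\eps|u-\chi(u)|\le u^2-\chi(u)^2$ therefore gives
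\begin{equation}\label{energy}
2\eps|dv_n|\le w_{n-1}^2-w_n^2+w_{n-1}dz_n+dz_nw_{n-1}+(dz_n)^2.
\end{equation}

For (a), take Cuculescu's projections with $q_0=1$, and put $z_n=q_nf_nq_n$ and $\zeta=q_\infty$. Then $\zeta f_n\zeta=\zeta z_n\zeta$. By \eqref{cuc}, $q_{n-1}f_nq_{n-1}=z_n+p_nf_np_n$, so $\mathcal E_{n-1}dz_n=-\mathcal E_{n-1}(p_nf_np_n)$ for $n\ge2$. Hence, for all $n\ge1$,
$$|\varphi(w_{n-1}dz_n)|\le\eps m_n,\qquad|\varphi(z_{n-1}dz_n)|\le\lambda m_n.$$
It follows that
$$\sum_{n\le N}\|dz_n\|_2^2=\|z_N\|_2^2-2\sum_{n\le N}\varphi(z_{n-1}dz_n)\le3\lambda\|f\|_1.$$
Summing the traces in \eqref{energy} gives $2\eps\|A\|_1\le5\lambda\|f\|_1$. Compression by $\zeta$ proves (a).

For (b), take $z_n=f_n$ and $a_n=\eps|dv_n|$. The mixed terms in \eqref{energy} are now martingale differences. Hence
$$2\sum_n\varphi(a_n)\le\|f\|_2^2\le\|f\|_1,\qquad2\,\mathcal E_n\sum_{m>n}a_m\le w_n^2+\mathcal E_n(f^2)\le2.$$
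Also $\|a_n\|_\infty\le\eps\|df_n\|_\infty\le1$. So the selfadjoint martingale $h=\sum_n\rho_n\otimes a_n^{1/2}$ satisfies $\|h\|_2^2\le\|f\|_1$ and $\|h\|_{\BMO}^2\le2$. Since $\eps A$ is the average of $h^2$ over the signs, \eqref{musat} gives $\|\eps A\|_r^r\le\|h\|_{2r}^{2r}\le C_r\|f\|_1$.

\emph{Averages.} Write $M_t=\E_{\lfloor t\rfloor}+T_t$. It suffices to obtain the error $C\eps$ in place of $\eps$. In (a) we use the projection $\zeta\le q_\infty$ of Section 3. For the dyadic martingale, start the above recursion at an index $n_0$ such that $\|f_n\|_\infty\le\eps$ for $n\le n_0$, and set $v_n=0$ for $n<n_0$. In (a), this choice does not affect Cuculescu's projections.

It remains to treat $T_t$. If, on each cell $J$ of a given order, a path is controlled by $A_J$ and lies between $\pm A_J$, then it is controlled by $3\sum_JA_J$, as in Lemma \ref{glue} (a). Let $Z$ be a selfadjoint step path of order $l$. Approximating it by $Z_t\1_{(\eps',\infty)}(|Z_t|)$ shows that it is $(\eps',A')$-controlled with
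$$A'=\frac3{\eps'}\sum_{t\in\Gamma_l}Z_t^2.$$
We take $\eps'=\eps(l+1)^{-2}$. For $Z=D^lf$, summation over $l$ and \eqref{Sp} with $p=2r$ prove (b). For $Z=Z^l$, estimate \eqref{Z} gives the bound required in (a) for the step paths in \eqref{exp}.

By \eqref{Y}, the terms $Y^{s,\sigma}$ with $s+\sigma>L=4\log_2(2\lambda/\eps)$ have total operator norm $\lesssim\eps$. For the other terms, put $h_k=p_{k+s}fp_{k+s}+p_{k+\sigma}fp_{k+\sigma}$. Then
$$-h_k\le p_{k+s}fp_{k+\sigma}+p_{k+\sigma}fp_{k+s}\le h_k.$$
So the increment of $Y^{s,\sigma}+Y^{\sigma,s}$ over a subinterval $I\subset[k,k+1)$ of a cell of order $s\vee\sigma$ lies between $\pm\kappa_I*h_k$. This path is therefore controlled by $3\sum_k\kappa_{[k,k+1]}*h_k$, whose trace is $\lesssim\|f\|_1$. There are at most $L^2\lesssim\lambda/\eps$ such terms, and (a) follows.
\end{proof}

\subsection{The weak type estimate}
For $\nu>2$, let $\K_\nu$ be the set of paths $y$ in the unit ball of $\N$ with the following property: for each $0<\eps<1$ there is a path $v$ with
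$$\sup_t\|y_t-v_t\|_\infty\le\eps,\qquad|v|_1\le\eps^{1-\nu}.$$

\begin{lem}\label{conv}
{\rm(a)} If $y\in\K_\nu$ and $q>\nu$, then $\|y\|_{V_q}\lesssim1$.

{\rm(b)} If $y^n\in\K_\nu$, $\sum a_na_n^*\le1$ and $\sum b_n^*b_n\le1$, then the weak$^*$ sum $\sum a_ny^nb_n$ belongs to $\K_\nu$.
\end{lem}
\begin{proof}
(a) For positive $\alpha,\beta\in L_{2q}(\N)$, the three lines theorem gives
$$\|\alpha z\beta\|_q^q\le\|\alpha^qz\beta^q\|_1\|z\|_\infty^{q-1}.$$
Thus $|v|_q^q\le|v|_1(2\sup_t\|v_t\|_\infty)^{q-1}$ for every bounded path $v$. Let $v^0=0$, and let $v^i$ approximate $y$ with $\eps=2^{-i}$. Then $y=\sum_{i\ge0}(v^{i+1}-v^i)$ and $|v^{i+1}-v^i|_q\lesssim2^{i(\nu-q)/q}$.

(b) The operation in question does not increase the uniform norm. It does not increase $|\cdot|_1$ either, because
$$\sum_i\Big\|\sum_n\alpha a_n(\Delta_iv^n)b_n\beta\Big\|_1\le\sum_n\|\alpha a_n\|_2|v^n|_1\|b_n\beta\|_2\le\|\alpha\|_2\|\beta\|_2\sup_n|v^n|_1.$$
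Apply it to the approximants and to their errors.
\end{proof}

In particular, $\K_\nu$ is stable under countable absolutely convex combinations.

In Proposition \ref{jump} (a), let $A_i$ correspond to $\eps=2^{-i}\lambda$, and put
\begin{equation}\label{H}
H=\sum_{i\ge0}(i+1)^{-2}2^{-i}A_i.
\end{equation}
Then $\|H\|_1\lesssim\|f\|_1$. Fix $\varrho>1$ and projections $\delta,\delta'\le\zeta$. By \eqref{ctl}, for every $\eps>0$ the path $\delta(\Phi f)\delta'$ is uniformly within $\eps$ of a path $v$ with
\begin{equation}\label{block}
|v|_1\le C_\varrho(\lambda/\eps)^\varrho\|\delta H\delta\|_\infty^{1/2}\|\delta'H\delta'\|_\infty^{1/2}.
\end{equation}
Here we use $A_0$ when $\lambda\le\eps\le C\lambda$, and $v=0$ for larger $\eps$. If $f\le1$ and $\lambda=1$, we may use Proposition \ref{jump} (b) instead. Then $\zeta=1$, and $\|H\|_r^r\le C_r\|f\|_1$ for all $1\le r<\infty$.

\begin{proof}[Proof of Theorem \ref{B} (i)]
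Fix $2<\nu<q$. For $f\in\N_{c,+}$, let $e=\zeta\wedge\1_{[0,\lambda]}(H)$. Then $\lambda\varphi(1-e)\lesssim\|f\|_1$, and \eqref{block} with $\varrho=\nu-1$ shows that $e(\Phi f)e\in C\lambda\K_\nu$. For general $f$, apply this to each $f^{(n)}$ in \eqref{dense} at height $2^{-n/2}\lambda$, and take the infimum of the projections. Lemma \ref{conv} completes the proof.
\end{proof}

\subsection{The strong type estimates}
\begin{lem}\label{atom}
Let $\nu>2$ and $0<\vartheta<1/(2\nu')$. Let $f\in\N_{c,+}$ satisfy $f\le1$ and $\|f\|_1\le\mu$. Then $\Phi f=ayb+(ayb)^*$ with $y\in\K_\nu$ and $a,b\ge0$, where
$$\|a\|_r^r\le C_r\mu\quad\Big(\frac1\vartheta<r<\infty\Big),\qquad\|b\|_r^r\le C_r\mu\quad\Big(\frac1{1-\vartheta}<r<\infty\Big).$$
\end{lem}
\begin{proof}
For $j<0$, let $\zeta^j$ and $H_j$ be given by Proposition \ref{jump} (a) and \eqref{H} at height $2^j$. Let $\zeta^0=1$, and let $H_0$ be given by Proposition \ref{jump} (b). Put $\omega_j=(1+|j|)^2$ and $G=\sum_{j\le0}\omega_j^{-1}H_j$, so that $\|G\|_1\lesssim\mu$. Define increasing projections by
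$$e_j=\1_{[0,2^j]}(H_0)\quad(j\ge0),\qquad e_j=e_{j+1}\wedge\zeta^j\wedge\1_{[0,2^j]}(G)\quad(j<0),$$
and let $\delta_j=e_j-e_{j-1}$. For all $j$ and all $1\le r<\infty$,
\begin{equation}\label{size}
\varphi(1-e_j)\le C_r\mu\min(2^{-j},2^{-jr}),\qquad e_j(\Phi_tf)e_j\lesssim2^j.
\end{equation}

Choose $1<\varrho\le\nu-1$ so close to $1$ that $\gamma=1-\varrho/\nu\ge2\vartheta$. Fix $i\le j$, and put $z^{ij}=\delta_i(\Phi f)\delta_j$ and $\sigma=2^{(i+j)/2}$. Since $\Phi_tf\ge0$, \eqref{size} gives $\|z_t^{ij}\|_\infty\lesssim\sigma$. Both $\delta_i$ and $\delta_j$ lie below $\zeta^{j\wedge0}$, and $\delta_nH_{j\wedge0}\delta_n\le\omega_j2^n$ for $n=i,j$. By \eqref{block}, $z^{ij}$ is within $\eps$ of a path $v$ with
$$|v|_1\lesssim\omega_j\sigma(2^j/\eps)^\varrho.$$
If $\eps\ge C\sigma$, we take $v=0$ instead. Otherwise we may multiply the right side by $(\sigma/\eps)^{\nu-1-\varrho}$. In both cases
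$$|v|_1\lesssim\omega_j\big(2^{j(1-\gamma)}\sigma^\gamma\big)^\nu\eps^{1-\nu}.$$
Since $\sigma\le2^{j(1-\gamma)}\sigma^\gamma\le2^{\vartheta i+(1-\vartheta)j}$, we conclude that
$$z^{ij}\in C\omega_j2^{\vartheta i+(1-\vartheta)j}\K_\nu.$$

Put $\alpha_i=C'\omega_i2^{\vartheta i}$ and $\beta_j=\omega_j^22^{(1-\vartheta)j}$, and define
$$a=\sum_i\alpha_i\delta_i,\qquad b=\sum_j\beta_j\delta_j,\qquad y=\sum_{i<j}\frac{z^{ij}}{\alpha_i\beta_j}+\frac12\sum_j\frac{z^{jj}}{\alpha_j\beta_j}.$$
As $\sum\omega_j^{-1}<\infty$, we have $y\in\K_\nu$ for $C'$ large. The bounds for $a$ and $b$ follow from \eqref{size}. By positivity and \eqref{size}, the projection $\bigwedge_je_j$ annihilates $\Phi_tf$ on both sides. Comparing blocks gives $\Phi f=ayb+(ayb)^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} (ii)]
Let $r_1=p/\theta$ and $r_2=p/(1-\theta)$. By hypothesis we can choose $2<\nu<q$ and $\vartheta$ with
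$$\frac1{r_1}<\vartheta<\min\Big(\frac1{2\nu'},\,1-\frac1{r_2}\Big).$$

We need two summation facts. First, suppose that $y^m\in\K_\nu$, that the row $(a_m)$ converges in $L_{r_1}$, and that the column $(b_m)$ converges in $L_{r_2}$. Polar decomposition of the row and of the column, together with Lemma \ref{conv} (b), gives $y\in\K_\nu$ with
\begin{equation}\label{sum}
\sum_ma_my^mb_m=\Big(\sum_ma_ma_m^*\Big)^{1/2}y\,\Big(\sum_mb_m^*b_m\Big)^{1/2}.
\end{equation}
Second, suppose that $1\le s_0<r<s_1<\infty$ and $\|h_m\|_{s_i}\lesssim2^{m/s_i}$ for $i=0,1$ and $m\in\Z$. The $J$-method of real interpolation for $(L_{s_0},L_{s_1})$ gives, for scalars $\gamma_m$,
\begin{equation}\label{Jm}
\Big\|\sum_m\gamma_mh_m\Big\|_r^r\lesssim\sum_m|\gamma_m|^r2^m.
\end{equation}

Let $f\in\N_{c,+}$ and $\lambda_m=\inf\{\lambda\ge0:\varphi(f>\lambda)\le2^{m-1}\}$. Write $f\1_{(\lambda_{m+1},\lambda_m]}(f)=\lambda_mg_m$, omitting zero terms. Then $g_m\in\N_{c,+}$, and
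$$f=\sum_m\lambda_mg_m,\qquad g_m\le1,\qquad\|g_m\|_1\le2^m,\qquad\sum_m\lambda_m^p2^m\lesssim\|f\|_p^p.$$
Let $a_m,y^m,b_m$ be given by Lemma \ref{atom} for $g_m$, with $\mu=2^m$. We apply \eqref{Jm} in $\N\overline\otimes\mathcal B(\ell_2)$ to $a_m\otimes e_{0m}$ and to $b_m\otimes e_{m0}$. It shows that the row $(\lambda_m^\theta a_m)$ has $L_{r_1}$-norm $\lesssim\|f\|_p^\theta$, and that the column $(\lambda_m^{1-\theta}b_m)$ has $L_{r_2}$-norm $\lesssim\|f\|_p^{1-\theta}$. By \eqref{sum},
$$\Phi f=ayb+(ayb)^*,\qquad y\in\K_\nu,\qquad\|a\|_{r_1}\|b\|_{r_2}\lesssim\|f\|_p.$$

For general $f$, apply this to the terms of \eqref{dense}. Normalize both outer factors of the $n$-th term to have norm $\lesssim(2^{-n}\|f\|_p)^{1/2}$, and sum each of the two series by \eqref{sum} or its adjoint. Lemma \ref{conv} (a) now gives the first estimate. If $q>p'$, we may take $\theta=1/2$. Then $r_1=r_2$, and \eqref{sum} merges the two terms into one.
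\end{proof}

\section*{Appendix. Proof of Theorem \ref{B} (iii)}
It suffices to disprove the first estimate, since $q\le p'$ means that $p/(2q')\le1/2$. Put $w=2q'$, and assume $p/w\le\theta\le1/2$. Both $p/\theta$ and $p/(1-\theta)$ are then at most $w$. So the corresponding Schatten norms dominate $\|\cdot\|_w$ and the operator norm.

Let $N=2^L$ with $L$ large. In the matrix algebra indexed by $0,\dots,N$, with the usual trace, set
$$X_n=N^{-1/2}\sum_{1\le m\le n}e_{0m},\qquad0\le n\le N.$$
We claim that
\begin{equation}\label{low}\tag{A.1}
\sum_{i=1,2}\|a_i\|_\infty\|b_i\|_w\gtrsim L^{1/w}
\end{equation}
whenever $|y^i|_q\le1$ and $\|X_n-a_1y_n^1b_1-a_2y_n^2b_2\|_\infty\le N^{-2}$ for all $n$.

We may assume that $\|a_i\|_\infty=1$. For $0\le l<L$, divide $\{1,\dots,N\}$ into $2^l$ consecutive blocks $I$ of equal length. Let $h_I$ be their normalized Haar vectors, and let $P_l$ be the projection onto their span. Let $\Delta_I$ denote the increment over the left half of $I$. The only nonzero row of $(\Delta_IX)P_l$ is $2^{-l/2-1}h_I$.

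Put $\beta_l=\|b_1P_l\|_w+\|b_2P_l\|_w$. Removing from $P_l$ at most $2^l/4$ singular directions of each $b_iP_l$, we obtain a projection $P\le P_l$ of rank at least $2^{l-1}$ with $\|b_iP\|_\infty\lesssim2^{-l/w}\beta_l$. On the one hand,
$$\sum_I\|e_{00}(\Delta_IX)P\|_\infty^2=2^{-l-2}\operatorname{rank}P\ge\frac18.$$
On the other hand, $\|e_{00}a_i\|_{2q}\le1$. By H\"older's inequality and the definition of $|y^i|_q$,
$$\Big(\sum_I\|e_{00}a_i(\Delta_Iy^i)b_iP\|_\infty^2\Big)^{1/2}\le2^{l(\frac12-\frac1q)}\|b_iP\|_{2q}\lesssim2^{l(\frac12-\frac1{2q}-\frac1w)}\beta_l=\beta_l.$$
The error contributes at most $2N^{-3/2}$ to this $\ell_2$-norm. Hence $\beta_l\gtrsim1$ for every $l$. The $P_l$ are mutually orthogonal and $w\ge2$, so $\sum_l\|b_iP_l\|_w^w\le\|b_i\|_w^w$. This proves \eqref{low}.

The sequence $(X_n)$ is the martingale generated by $X_N$ for the filtration whose $n$-th algebra is spanned by the identity and the $e_{ij}$ with $i,j\le n$. Since $\|X_N\|_p=1$, \eqref{low} disproves the estimate for martingales.

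For averages, let $\M$ be the same matrix algebra. We have $\widehat K_t(\xi)\to1$ as $t\to+\infty$, and $\widehat K_t(\xi)\to0$ as $|\xi|\to\infty$. Starting from $t_0=0$, we can therefore choose $\xi_1,t_1,\xi_2,t_2,\dots$ in turn, with $t_n$ increasing, so that
$$|\widehat K_{t_n}(\xi_m)-\1_{\{m\le n\}}|\le N^{-2}\qquad(0\le n\le N,\ 1\le m\le N).$$
Let $U(x)=\operatorname{diag}(1,e^{2\pi i\xi_1\cdot x},\dots,e^{2\pi i\xi_N\cdot x})$ and $f(x)=\1_{\{|x|<2\}}X_NU(x)$. Then $\|f\|_p\lesssim1$, and
$$\|M_{t_n}f(x)U(x)^*-X_n\|_\infty\le N^{-2}\qquad(|x|<1).$$
Suppose that $M_tf=a_1y_t^1b_1+a_2y_t^2b_2$ with $\|y^i\|_{V_q}\le1$. Test the definition of $|y^i|_q$ on constant matrices times indicator functions. This shows that $|(y_{t_n}^i(x))_n|_q\le1$ for almost every $x$. By \eqref{low},
$$\sum_{i=1,2}\|a_i(x)\|_\infty\|b_i(x)\|_w\gtrsim L^{1/w}\qquad\text{for almost every }|x|<1.$$
Taking the $L_p$-norm in $x$ and using H\"older's inequality, we get
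$$\|a_1\|_{p/\theta}\|b_1\|_{p/(1-\theta)}+\|a_2\|_{p/(1-\theta)}\|b_2\|_{p/\theta}\gtrsim L^{1/w}.$$
Since $L$ is arbitrary, the estimate also fails for averages. \qed

\end{document}
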